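# Rectified flow: the sharp threshold for existence and the minimax rate of estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rectified flow, also called flow matching, is meant to turn the independent coupling of two distributions into a transport map. We determine how much smoothness this requires and how well the map can be estimated. For compactly supported densities with $a$ and $b$ derivatives in $L^2$, the map exists and is unique if $a+b\ge 1/2$. If $a+b<1/2$ it can fail to exist, even for Hölder densities bounded above and below on a cube. For $\beta$-Hölder densities with $\beta>1/2$, the pointwise minimax rate is $n^{-(\beta+1)/(2\beta+d)}$ for $d\ge3$ and $\sqrt{\log n/n}$ for $d=2$. An explicit estimator attains this rate and, for $d\geq 3$, satisfies a central limit theorem. This answers a question of Mena, Kuchibhotla and Wasserman, who expected slower rates.

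## 1. Introduction

Let $X_0\sim p_0$ and $X_1\sim p_1$ be independent random vectors in $\mathbb R^d$ with finite second moments, and let $X_t=(1-t)X_0+tX_1$. Put
$$\mathcal B_{t,z}(f,g)=\int (1,w)\,f(z-tw)\,g(z+(1-t)w)\,dw\in\mathbb R^{1+d},\qquad m_t(z)=(\rho_t(z),j_t(z))=\mathcal B_{t,z}(p_0,p_1).$$
Then $\rho_t$ is the density of $X_t$. The rectified velocity of Liu, Gong and Liu [16] is
$$v_t(z)=\mathbb E[X_1-X_0\mid X_t=z]=j_t(z)/\rho_t(z).$$

A *rectified process* is a random absolutely continuous curve $(Z_t)_{0\le t\le1}$ such that $Z_t\sim\rho_t$ for all $t$ and, almost surely, $\dot Z_t=v_t(Z_t)$ for a.e. $t$. One always exists by the superposition principle [2, Theorem 8.2.1]. Chambolle and Hertrich [6] call the law of $(Z_0,Z_1)$ a weak rectified coupling. The method yields a transport map, the *rectified map* $R$, when $Z_1=R(Z_0)$.

### Previous results

*Existence.* The original theory [16] assumes that the ODE has unique solutions. This has been verified for Gaussian and other smooth source distributions [4, 13]. Mena, Kuchibhotla and Wasserman [18] verified it in two further settings:

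- smooth strongly log-concave densities on $\mathbb R^d$;
- positive densities on a convex body with an Osgood, hence nearly Lipschitz, modulus of continuity.

Failures are known for dependent couplings [6, 13], and they occur trivially for atomic sources. I know of no earlier failure for the independent coupling of two densities.

*Estimation.* For $\beta$-smooth densities and $d\ge2$, the best known pointwise rates are those of [18]. They are $n^{-\beta/(2\beta+d-1)}$ in the log-concave case and $n^{-\beta/(2\beta+d(d-1)/(d+1))}$ on convex bodies. Smooth optimal transport maps can be estimated at the faster rate $n^{-(\beta+1)/(2\beta+d)}$, up to logarithms [15], with a central limit theorem on the torus [17].

The authors of [18] leave open whether rectified flow can match optimal transport, and write that they "don't expect better rates". Balakrishnan [3] recently recorded the lower bound $n^{-(\beta+1)/(2\beta+d)}$ in integrated loss, and its gap from [18].

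### New results

**Theorem 1 (existence and uniqueness).** *Let $p_0\in H^a(\mathbb R^d)$ and $p_1\in H^b(\mathbb R^d)$ have compact support, with $a,b\ge0$ and $a+b\ge1/2$. Then the rectified process is unique in law, and for each $t\in[0,1]$ the whole path is a.s. a Borel function of $Z_t$. In particular, the rectified map exists, is unique, and is invertible up to null sets.*

No positivity, continuity or convexity is assumed. The theorem covers uniform distributions on bounded sets of finite perimeter. It also covers $C^a$ and $C^b$ densities on bounded Lipschitz domains when $a,b>0$ and $a+b>1/2$, because such a $C^a$ function, extended by zero, lies in $H^c$ for every $c<\min(a,1/2)$.

**Theorem 2 (sharpness).** *Let $d\ge2$ and let $a,b>0$ satisfy $a+b<1/2$. There are densities $p_0\in C^a([0,1]^d)$ and $p_1\in C^b([0,1]^d)$, bounded away from zero on the cube, such that in no rectified process is $Z_1$ a function of $Z_0$.*

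For equally smooth marginals the critical exponent is therefore $1/4$. In particular, Brenier's theorem, which gives an optimal transport map between any two such densities, has no analogue for rectified flow.

For estimation, fix $d\ge2$, $\beta>1/2$ and a sufficiently large $L$. Let $\mathcal P$ be either of the following classes of densities.

- **(B)** $\Omega$ is a given convex body. The density $p$ vanishes off $\Omega$. On $\Omega$ it is at least $1/L$ and agrees with a function of $C^\beta(\mathbb R^d)$-norm at most $L$.
- **(U)** $\Omega=\mathbb R^d$, $\;p(x)\ge L^{-1}e^{-L|x|^2}$, and $\|p\|_{C^\beta(B(x,1))}\le Le^{-|x|^2/L}$ for all $x$.

For suitable $L$, class (U) contains any log-concave density of the type used in [18], and any finite mixture of nondegenerate Gaussians. In both classes $R(x)$ is defined at every $x\in\Omega^\circ$ (Lemma 7). We observe independent samples of size $n$ from $p_0$ and $p_1$.

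**Theorem 3 (minimax rate).** *For every $x\in\Omega^\circ$,*
$$\inf_{\hat R}\ \sup_{p_0,p_1\in\mathcal P}\big(\mathbb E|\hat R(x)-R(x)|^2\big)^{1/2}\asymp r_n:=\begin{cases}n^{-(\beta+1)/(2\beta+d)},&d\ge3,\\ \sqrt{\log n/n},&d=2.\end{cases}$$
*The estimator of Section 5 with $h=n^{-1/(2\beta+d)}$ attains this rate, uniformly for $x$ in compact subsets of $\Omega^\circ$.*

The estimator is built from explicit sums and integrals involving a kernel $K$. It needs no optimization over a function class. To describe its limit law, set, for $i=0,1$,
$$\Gamma^i_s(u)=s^{-d-1}\,u\,p_i(\mathbb EX_i+u/s),\qquad \Psi_i=\int_0^1K*\Gamma_s^i\,ds+\int_1^\infty\Gamma_s^i\,ds,\qquad \Sigma_i=\int\Psi_i\Psi_i^\top du.$$

**Theorem 4 (central limit theorem).** *Let $d\ge3$, $p_0,p_1\in\mathcal P$ and $h=n^{-1/(2\beta+d)}/\log n$. For almost every $x\in\Omega$,*
$$\sqrt{nh^{d-2}}\,\big(\hat R(x)-R(x)\big)\ \Rightarrow\ N\Big(0,\ \frac{\nabla R(x)\,\Sigma_1\nabla R(x)^\top}{p_0(x)}+\frac{\Sigma_0}{p_1(R(x))}\Big),$$
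*and the covariance is positive definite.*

This is the scaling obtained for optimal transport in [17]. We do not settle existence at the Hölder endpoint $a+b=1/2$, or the minimax rate for $1/4<\beta\le1/2$.

*Sources of the methods.* Theorem 1 combines velocity averaging, in the spirit of [12], with the logarithmic functional of Crippa and De Lellis [7]. Theorem 2 uses the infinite-mixing mechanism of Aizenman [1] and Depauw [8], implemented by successive shears as in [9]. The main work there is to realize such shears as a rectified velocity. Our estimator refines a hybrid suggested in [18], using a classical bias correction for quadratic functionals [5].

*Notation.* We write $\bar t=\min(t,1-t)$. Constants $c,C>0$ may change from line to line. Hats denote Fourier transforms in Sections 2–3 and estimators elsewhere.

## 2. Proof of Theorem 1

For a function $\Phi$ on $\mathbb R^d$, let
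$$[\Phi]_a^2=\int|\xi|^{2a}|\Phi(\xi)|^2d\xi+\sup_{|\theta|=1}\int_0^\infty r^{2a}|\Phi(r\theta)|^2dr.$$
If $f\in H^a$ has compact support, then $[\hat f]_a<\infty$. Indeed, Cauchy–Schwarz on the bounded support gives
$$|\hat f(r\theta)|^2\le C\int_{\theta^\perp}\Big|\int_{\mathbb R} f(u\theta+y)e^{-iru}du\Big|^2dy.$$
Multiply by $r^{2a}$, integrate in $r$, and apply Plancherel's theorem.

**Lemma 5 (averaging).** *If $a,b\ge0$ and $a+b=1/2$, then*
$$\int_0^1t(1-t)\int|\xi|^2\,|\Phi_0((1-t)\xi)|^2\,|\Phi_1(t\xi)|^2\,d\xi\,dt\le C[\Phi_0]_a^2[\Phi_1]_b^2.$$

*Proof.* Substitute $\theta=\xi/|\xi|$, $r=(1-t)|\xi|$ and $r'=t|\xi|$. The integral becomes
$$\int_{S^{d-1}}\int_0^\infty\!\!\int_0^\infty rr'(r+r')^{d-2}\,|\Phi_0(r\theta)|^2|\Phi_1(r'\theta)|^2\,dr\,dr'\,d\theta.$$
Since $\min(r,r')\le r^{2a}r'^{2b}$, the weight is at most $C(r^{d-1}+r'^{d-1})r^{2a}r'^{2b}$. In each of the two resulting terms, bound the radial integral that lacks the power $d-1$ by its supremum over $\theta$. ∎

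**Lemma 6.** *Let $p_0,p_1\in L^2$ have compact support. Let $I\subset[0,1]$ be a closed interval with*
$$\int_I t(1-t)\|\nabla m_t\|_{L^2}^2\,dt<\infty.\tag{1}$$
*Then all rectified processes have the same law on $I$. For each $t_0\in I$, the path on $I$ is a.s. a Borel function of $Z_{t_0}$.*

*Proof.* The field $v$ is bounded. For $0<t<1$, $m_t$ is continuous, being a sum of convolutions of $L^2$ functions. Let $M_t$ be the Hardy–Littlewood maximal function of $|\nabla m_t|$. We use the standard inequalities
$$|m_t(z)-m_t(z')|\le C|z-z'|\big(M_t(z)+M_t(z')\big),\qquad \|M_t\|_2\le C\|\nabla m_t\|_2.$$
Where $\rho_t(z),\rho_t(z')>0$,
$$\rho_t(z)\big(v_t(z)-v_t(z')\big)=j_t(z)-j_t(z')-v_t(z')\big(\rho_t(z)-\rho_t(z')\big).$$
By symmetry we may divide by the larger of the two densities. Hence
$$\frac{|v_t(z)-v_t(z')|}{|z-z'|}\le C\Big(\frac{M_t(z)}{\rho_t(z)}+\frac{M_t(z')}{\rho_t(z')}\Big).$$

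Let $Z,Z'$ be rectified processes on one probability space with $Z_{t_0}=Z'_{t_0}$. Since $Z_t\sim\rho_t$, the density cancels:
$$\mathbb E\frac{M_t(Z_t)}{\rho_t(Z_t)}=\int_{\{\rho_t>0\}}M_t\le C\|\nabla m_t\|_2.$$
The same holds for $Z'$. Use this where $\bar t\ge\delta$, and use boundedness of $v$ where $\bar t<\delta$. This gives
$$\mathbb E\sup_{t\in I}\log\Big(1+\frac{|Z_t-Z_t'|}{\delta}\Big)\le\mathbb E\int_I\frac{|v_t(Z_t)-v_t(Z_t')|}{\delta+|Z_t-Z_t'|}dt\le C+C\int_{I\cap[\delta,1-\delta]}\|\nabla m_t\|_2\,dt.$$
By (1) and Cauchy–Schwarz, the right side is $O(\sqrt{\log(1/\delta)})$. Divide by $\log(1/\delta)$ and let $\delta\to0$. Fatou's lemma gives $Z=Z'$ on $I$ almost surely.

Any two rectified processes can be coupled so that they agree at $t_0$ and are conditionally independent given that value. They then coincide on $I$, which proves uniqueness. Applied to two copies of one process, this shows that the conditional law of the path on $I$ given $Z_{t_0}$ is a point mass. ∎

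Each component of $\hat m_t(\xi)$ is a sum of at most two terms
$$\pm\hat f((1-t)\xi)\,\hat g(t\xi),\qquad f\in\{p_0,\,x_ip_0\},\quad g\in\{p_1,\,x_ip_1\}.\tag{2}$$
Decrease $a$ and $b$ until $a+b=1/2$. Lemma 5 then gives (1) on $[0,1]$, and Lemma 6 proves Theorem 1. ∎

## 3. Proof of Theorem 2

We work in $d=2$ until the last step. Change time by $s=t/(1-t)$ and put $Y_s=Z_t/(1-t)$. Then $Y_s$ has the law of $X_0+sX_1$, and
$$\dot Y_s=u_s(Y_s),\qquad u_s(y)=\mathbb E[X_1\mid X_0+sX_1=y].$$
We will put plane waves into $p_0$ and matching waves of varying frequency into $p_1$. The $k$-th pair produces a shear during a short time window. These windows accumulate at $s=1$ from the right.

Fix $0<\eta\le1/8$ with $a+b+3\eta<1/2$, and an integer $M\ge2/\eta$. Set
$$N_k=2^{k^3},\quad \tau_k=N_k^{-\eta},\quad A_k=\frac{4^k}{N_{k-1}},\quad \nu_k=N_k(1,2^{-k})\in\mathbb Z^2,\quad e_k=(-2^{-k},1).$$
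Then $A_k=N_k^{-1+o(1)}$, $\;\nu_k\cdot e_k=0$, and $\nu_k\cdot e_{k+1}=2^{-k-1}N_k$. Sums run over $k>k_0$, where $k_0$ is large. All constants are independent of $k_0$.

### Step 1. A mixing sequence of shears

The maps $S_k(y)=y+A_k\cos(\nu_k\cdot y)e_k$ preserve normalized Lebesgue measure on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$. Let $f_{k_0}(y)=e^{i\nu_{k_0}\cdot y}$ and $f_k=f_{k-1}\circ S_k$.

Since $\operatorname{Lip}S_k\le4^{k+1}N_k/N_{k-1}$, induction gives $\operatorname{Lip}f_k\le2^{2k^2}N_k$. Therefore
$$\operatorname{Lip}f_{k-1}\le2^{-k^2}N_k.\tag{3}$$
We claim that
$$\limsup_{k\to\infty}|\langle f_k,G\rangle|\le C2^{-k_0/2}\|G\|_2\qquad\text{for all }G\in L^2(\mathbb T^2).\tag{4}$$

Let $\Pi_k$ project onto the frequencies $\xi$ with $|\xi\cdot e_{k+1}|<2^{-k-2}N_k$. Note that $\Pi_{k_0}f_{k_0}=0$. Put $g=(1-\Pi_{k-1})\Pi_kf_{k-1}$. By (3),
$$\|f_{k-1}-g\|_2\le\|\Pi_{k-1}f_{k-1}\|_2+2^{k+3-k^2}.$$
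For a frequency $\xi$ of $g$, expand $e^{i\xi\cdot S_k(y)}=\sum_{l\in\mathbb Z}c_le^{i(\xi+l\nu_k)\cdot y}$. The projection $\Pi_k$ removes every term with $l\ne0$. The remaining coefficient is the Bessel function $c_0=J_0(A_k\,\xi\cdot e_k)$. Here $|A_k\,\xi\cdot e_k|\ge2^{k-1}$, and $|J_0(u)|\le C|u|^{-1/2}$. Thus $\|\Pi_k(g\circ S_k)\|_2\le C2^{-k/2}$, and
$$\|\Pi_kf_k\|_2\le\|\Pi_{k-1}f_{k-1}\|_2+C2^{-k/2}.$$
Summing gives $\|\Pi_kf_k\|_2\le C2^{-k_0/2}$. Since $\Pi_kG\to G$ in $L^2$, (4) follows.

### Step 2. The oscillations

Let $\zeta_0$ be the convolution of a smooth compactly supported probability density with $2M+1$ copies of the uniform density on $[-\pi,\pi]^2$. Choose $\ell\ge10$ with $\operatorname{supp}\zeta_0\subset B(0,\ell)$. The function $\zeta=\zeta_0*1_{B(0,5\ell)}$ equals $1$ on $B(0,4\ell)$ and is supported in $B(0,6\ell)$. The zeros of the Fourier transform of the uniform density give
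$$\int\zeta_0(w)w^\alpha e^{i\nu\cdot w}dw=\int\zeta(w)w^\alpha e^{i\nu\cdot w}dw=0\qquad(0\ne\nu\in\mathbb Z^2,\ |\alpha|\le2M).\tag{5}$$

Let
$$\gamma(\sigma)=\log\frac{\sinh(7\ell\sigma)}{7\ell\sigma}$$
be the cumulant generating function of the uniform law on $[-7\ell,7\ell]$. Let $\gamma^*$ be its Legendre transform. Near $0$, put $\theta=(\gamma^*)'=(\gamma')^{-1}$.

Choose $\chi\in C_c^\infty(1/3,2/3)$ with $\int\chi=1$. Choose $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$ and $\int u\psi(u)\,du=1$. Define $P=\sum P_k$ and $Q=\sum Q_k$, where
$$P_k(x)=N_k^{-a-\eta}\,\zeta(x)\cos(\nu_k\cdot x),$$
$$Q_k(w)=B_k\,\chi\big(\theta(r)/\tau_k\big)\,\psi(w_2)\cos\big(N_k(r+\gamma^*(r))-\pi/4\big),\qquad r=w_1+2^{-k}w_2.$$
The function $Q_k$ is supported where $r\asymp\tau_k$ and $|w_2|\le1$. Its amplitude is fixed by
$$N_k^{-a-\eta}B_k\sqrt{\frac{\pi\gamma''(0)}{2N_k}}=(14\ell)^2\frac{A_k}{\tau_k}.\tag{6}$$
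Hence $B_k=N_k^{a-1/2+2\eta+o(1)}\le N_k^{-b-\eta}$. This is where $a+b<1/2$ is used. It follows that $P\in C^a$ and $Q\in C^b$, with norms tending to $0$ as $k_0\to\infty$.

Let $U_k$ be the $\tau_k^2N_k$-neighbourhood of the points $\pm\nu_k$. Let $V_k$ be the $\tau_k^2N_k$-neighbourhood of the segments $\pm[1+\tau_k/3,\,1+2\tau_k/3]\,\nu_k$. For every $D$, uniformly for $\phi$ in bounded subsets of $C^\infty$,
$$\begin{aligned}|\widehat{\phi P_k}(\xi)|&\le C_D(N_k+|\xi|)^{-D}&&(\xi\notin U_k),\\ |\widehat{\phi Q_k}(\xi)|&\le C_D(N_k+|\xi|)^{-D}&&(\xi\notin V_k).\end{aligned}\tag{7}$$
To see this, write each cosine as two exponentials. The total phase has gradient at least $c\tau_k^2(N_k+|\xi|)$ and higher derivatives $O(N_k)$. Each derivative of the amplitude costs $O(\tau_k^{-1})$. So each integration by parts gains a factor $C\tau_k^{-4}(N_k+|\xi|)^{-1}\le C(N_k+|\xi|)^{-1/2}$.

Put $U=\bigcup U_k$ and $V=\bigcup V_k$. Both $U_k$ and $V_k$ lie in the double cone $|\xi_2/\xi_1-2^{-k}|<2^{-k-2}$, and these cones are disjoint. Comparing lengths within one cone gives, for $s>0$,
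$$sU_k\cap V\ne\emptyset\quad\Longrightarrow\quad s-1\in[\tau_k/4,\,3\tau_k/4].\tag{8}$$

### Step 3. The densities

We first correct $Q$ so that each wave has negligible effect at times much closer to $s=1$ than its own window.

Let $\mathcal N=\{0\}\cup\{\pm\nu_k:k>k_0\}$. Choose real polynomials $\pi_\alpha$ of degree at most $M$ with $\int\zeta_0\pi_\alpha w^{\alpha'}dw=\delta_{\alpha\alpha'}$ for $|\alpha|,|\alpha'|\le M$. Define
$$Q^\circ(w)=\zeta_0(w)\sum_{\nu\in\mathcal N}\sum_{|\alpha|\le M}\widehat{w^\alpha Q}(\nu)\,\pi_\alpha(w)\,e^{i\nu\cdot w},\qquad H=Q-Q^\circ.$$
The function $Q^\circ$ is real. Since $\mathcal N\cap V=\emptyset$, (7) shows that $Q^\circ$ is smooth and tends to $0$ in $C^\infty$ as $k_0\to\infty$. By (5),
$$\widehat{w^\alpha H}(\nu)=0\qquad(\nu\in\mathcal N,\ |\alpha|\le M).\tag{9}$$
For large $k_0$ we have $|P|,|H|\le1/2$. Set
$$p_0(x)\propto e^{-x_1}(1+P(x))\,1_{[-15\ell,15\ell]^2}(x),\qquad p_1(w)\propto e^{-w_1}(1+H(w))\,1_{[-7\ell,7\ell]^2}(w).$$
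On their squares these densities are $C^a$ and $C^b$ respectively. They are bounded above and below there, uniformly in $k_0$.

### Step 4. The velocity

Write $\mathbf e=(1,0)$. We show that for $|y|\le\ell$ and $\sigma\in[\tau_{k+1},\tau_k]$,
$$u_{1+\sigma}(y)=\gamma'(\sigma)\mathbf e+\frac{A_k}{\tau_k}\,\chi(\sigma/\tau_k)\cos\big(\nu_k\cdot(y-\gamma(\sigma)\mathbf e)\big)\,e_k+O(A_k).\tag{10}$$

Let $s=1+\sigma$. Then $y-sw\in\operatorname{supp}p_0$ for all $w\in\operatorname{supp}p_1$. Hence $u_s(y)=I_1/I_0$, where
$$(I_0,I_1)=\int_{[-7\ell,7\ell]^2}(1,w)\,e^{\sigma w_1}\big(1+P(y-sw)\big)\big(1+H(w)\big)\,dw.$$
Expand the product, noting that $\sigma^M\le N_k^{-2}\le A_k$.

The term containing neither $P$ nor $H$ equals $(14\ell)^2e^{\gamma(\sigma)}(1,\gamma'(\sigma)\mathbf e)$.

The term containing only $P$ is $O(\sigma^M)$. Indeed, $w\mapsto P(y-sw)$ is supported in the square and, by (5), is orthogonal to polynomials of degree at most $M$. The bound follows by Taylor expansion of $e^{\sigma w_1}$.

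On the support of $H$ we have $\zeta(y-sw)=1$. The terms containing $H$ therefore sum to
$$E_0(\sigma)+\sum_lN_l^{-a-\eta}\operatorname{Re}\big(e^{i\nu_l\cdot y}E_{\nu_l}(\sigma)\big),\qquad E_\nu(\sigma)=\int(1,w)\,e^{\sigma w_1-i(1+\sigma)\nu\cdot w}H(w)\,dw.$$
By (9), each $E_\nu$ has a zero of order at least $M$ at $\sigma=0$. In particular $E_0(\sigma)=O(\sigma^M)$. For the sum there are three cases.

*Case $l<k$.* By (7) and (8), the $M$-th derivative of $E_{\nu_l}$ is bounded on $[0,\tau_l/4)$, uniformly in $l$. This interval contains $\sigma$, so $E_{\nu_l}(\sigma)=O(\sigma^M)$.

*Case $l>k$.* Here $\sigma>3\tau_l/4$, so (7) and (8) give $E_{\nu_l}(\sigma)=O(N_l^{-2})$.

*Case $l=k$.* Up to $O(N_k^{-2})$, only the positive-frequency half of $Q_k$ contributes. Writing $w=r\mathbf e+w_2e_k$, its contribution is
$$\frac{B_k}{2}e^{-i\pi/4}\iint(1,r\mathbf e+w_2e_k)\,e^{\sigma(r-2^{-k}w_2)}\,\chi\big(\theta(r)/\tau_k\big)\psi(w_2)\,e^{iN_k(\gamma^*(r)-\sigma r)}\,dr\,dw_2.$$
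We use stationary phase in the following form [14, Theorem 7.7.5]. On a fixed interval, for a bounded family of smooth phases with $\varphi''\ge c$ and critical point $r_0$, and for compactly supported $g$,
$$\int g\,e^{iN\varphi}\,dr=e^{i\pi/4}\sqrt{\frac{2\pi}{N\varphi''(r_0)}}\;e^{iN\varphi(r_0)}g(r_0)+O\big(N^{-1}\|g\|_{C^2}\big).$$
In our integral, $r_0=\gamma'(\sigma)=O(\tau_k)$, $\;\varphi(r_0)=-\gamma(\sigma)$ and $\varphi''(r_0)=1/\gamma''(\sigma)$. The error is $O(N_k^{-1}\tau_k^{-2})=O(N_k^{-1/2}\tau_k)$. The two moment conditions on $\psi$ now give
$$E_{\nu_k}(\sigma)=B_k\sqrt{\frac{\pi\gamma''(0)}{2N_k}}\,\Big[e^{-iN_k\gamma(\sigma)}\chi(\sigma/\tau_k)\,(0,e_k)+O(\tau_k)\Big]+O(N_k^{-2}).$$

Insert (6), add the terms, and divide $I_1$ by $I_0=(14\ell)^2e^{\gamma(\sigma)}+O(A_k)$. This proves (10).

### Step 5. The process branches at $s=1$

Take any rectified process. Put $\tilde Y_\sigma=Y_{1+\sigma}-\gamma(\sigma)\mathbf e$ and $y_k=\tilde Y_{\tau_{k+1}}$. Let $\mathcal D=[-\pi,\pi]^2$.

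Since $u$ is bounded, on the event $\{Y_1\in\mathcal D\}$ we have $|Y_{1+\sigma}|\le\ell$ for $0\le\sigma\le\tau_{k_0+1}$. By (10) and $\nu_k\cdot e_k=0$, the phase $\nu_k\cdot\tilde Y_\sigma$ varies by $O(N_kA_k\tau_k)$ on $[\tau_{k+1},\tau_k]$. Integrating (10) over this interval gives
$$y_{k-1}=S_k(y_k)+O\big(A_k\tau_k(1+N_kA_k)\big).$$
By (3), $|f_k(y_k)-f_{k-1}(y_{k-1})|\le N_k^{-\eta/2}$. Thus, on $\{Y_1\in\mathcal D\}$,
$$|f_k(y_k)-f_{k_0}(y_{k_0})|\le2^{-k_0/2}\qquad\text{for all }k\ge k_0.$$

Let $G$ be continuous and supported in $\mathcal D$, with $|G|\le1$. As $k\to\infty$, $y_k\to Y_1$ uniformly. Also, the density of $y_k$ converges in $L^1$ to the density $\varrho$ of $X_0+X_1$, which satisfies $c\le\varrho\le C$ on $\mathcal D$. By (4),
$$\big|\mathbb E\,f_{k_0}(y_{k_0})G(Y_1)\big|\le2^{-k_0/2}+\limsup_k\Big|\int f_kG\varrho\Big|\le C2^{-k_0/2}.$$
By approximation, this holds for all Borel $G$ with $|G|\le1_{\mathcal D}$.

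If $y_{k_0}$ were a function of $Y_1$, we could choose $G(Y_1)=\overline{f_{k_0}(y_{k_0})}\,1_{\mathcal D}(Y_1)$. This would give $c\le\mathbb P(Y_1\in\mathcal D)\le C2^{-k_0/2}$, which is false for large $k_0$.

Let $t_*$ correspond to $s=1+\tau_{k_0+1}$. We have proved that *$Z_{t_*}$ is not a function of $Z_{1/2}$.*

### Step 6. The branching is not undone at other times

We verify (1) on $[0,1/2]$ and on $[t_*,1]$. In (2), write $f=f^\flat+\phi P$ and $g=g^\flat+\tilde\phi Q$. Here $\phi,\tilde\phi$ are smooth, and $f^\flat,g^\flat$ are smooth functions times indicators of squares.

The functions $f^\flat,g^\flat$ lie in $H^c$ for all $c<1/2$. The functions $\phi P,\tilde\phi Q$ lie in $H^c$ for some $c>0$. So Lemma 5 handles every product containing $f^\flat$ or $g^\flat$.

At the times in question, (8) shows that each $\xi$ satisfies $(1-t)\xi\notin U$ or $t\xi\notin V$. Put $\Theta(\xi)=(1+|\xi|)^{-3}$. Then (7) gives
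$$\big|\widehat{\phi P}((1-t)\xi)\,\widehat{\tilde\phi Q}(t\xi)\big|\le C\,\Theta((1-t)\xi)\,\big|\widehat{\tilde\phi Q}(t\xi)\big|+C\,\big|\widehat{\phi P}((1-t)\xi)\big|\,\Theta(t\xi).$$
Since $[\Theta]_{1/2}<\infty$, Lemma 5 handles these terms too.

By Lemma 6, $Z_0$ is a function of $Z_{1/2}$, and $Z_{t_*}$ is a function of $Z_1$. If $Z_1$ were a function of $Z_0$, then $Z_{t_*}$ would be a function of $Z_{1/2}$. This contradicts Step 5.

### Step 7. The unit cube

Replacing $X_1$ by $cX_1$ replaces $Y_s$ by $Y_{cs}$, and hence $(Z_0,Z_1)$ by $(Z_0,cZ_1)$. Take $c=15/7$, and then apply one affine map to both marginals. This gives the example on $[0,1]^2$.

For $d>2$, take the product of each density with the uniform density on $[0,1]^{d-2}$. The velocity splits, so any rectified process is a pair $(Z',Z'')$ of rectified processes for the two factors. By Theorem 1, $Z_t''$ and $Z_0''$ determine each other. Since $Z_t'$ is independent of $Z''_t$, it is independent of $Z_0''$.

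Apply this at rational $t$ and use continuity of paths. It follows that, conditionally on almost every value of $Z_0''$, the process $Z'$ is a planar rectified process. If $Z_1$ were a function of $Z_0$, these conditional processes would contradict Step 6. ∎

## 4. The flow in the statistical models

From now on $p_0,p_1\in\mathcal P$, and constants are uniform over $\mathcal P$. Put $F(x)=e^{-|x|^2/L}$. In both models,
$$p_i\le CF,\qquad F(y)^{1/3}F(y+w)\le e^{-c|w|^2}.\tag{11}$$
By dominated convergence, $m_t(z)$ is bounded and continuous on $[0,1]\times\Omega^\circ$. Restricting its defining integral to small $|w|$ shows that $\rho_t\ge c$ on each compact subset of $\Omega^\circ$.

**Lemma 7.** *For each compact $\Omega_0\subset\Omega^\circ$ there is a compact convex $\Omega_1\subset\Omega^\circ$ with the following properties.*

1. *On $\Omega_1$, both $m_t$ and $v_t$ are Lipschitz with constant $\Lambda(t)=C\bar t^{-1/2}$.*
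2. *For $x\in\Omega_0$, the equation $\dot z_t=v_t(z_t)$, $z_0=x$, has a unique solution on $[0,1]$, and $B(z_t,c)\subset\Omega_1$ for all $t$.*

Every rectified process therefore follows these trajectories, and $R(x)=z_1$.

*Proof.* We first prove (1) on any compact convex subset of $\Omega^\circ$. By symmetry, assume $t\le1/2$. Put $s=t/(1-t)$ and $y=z/(1-t)$. The components of $m_t(z)$ are combinations, with uniformly smooth coefficients, of
$$A(y)=\int f(y-sw)g(w)\,dw,\qquad f=p_0,\quad g\in\{p_1,\,w_ip_1\}.$$
Fix $\alpha\in(1/2,1)$ with $\alpha\le\beta$, and let $\Delta_uf=f(\cdot+u)-f$. Suppose that $\|f\|_{C^\alpha(\mathbb R^d)}+\|g\|_1\le C$ and $\|\Delta_ug\|_1\le C|u|^\alpha$. Then
$$|\Delta_u^2A(y)|=\Big|\int\Delta_uf(y-sw)\,\Delta_{u/s}g(w)\,dw\Big|\le C|u|^\alpha\min(1,|u|/s)^\alpha.$$
Iterate the identity $2\Delta_u=\Delta_{2u}-\Delta_u^2$. Since $A$ is bounded and $2\alpha>1>\alpha$,
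$$\frac{\|\Delta_uA\|_\infty}{|u|}\le\sum_{k\ge0}\frac{\|\Delta^2_{2^ku}A\|_\infty}{2^{k+1}|u|}\le Cs^{\alpha-1}\le Ct^{-1/2}.$$
This covers (U).

In (B), write $p_0=f1_\Omega$ with $f\in C^\alpha(\mathbb R^d)$, and consider
$$A(y,y')=\int f(y-sw)\,\big[1_\Omega(y'-sw)g(w)\big]\,dw.$$
The bracket is a Hölder function times the indicator of a convex subset of $\Omega$. It therefore satisfies the assumptions on $g$, and we obtain the Lipschitz bound in $y$. For $t$ below a fixed positive constant, the indicator equals $1$ for all $w\in\Omega$. For larger $t$, moving $y'$ by $u$ changes it on a set of volume $O(|u|)$. So $A$ is uniformly Lipschitz in $y'$. This proves (1).

For (2), it now suffices to confine trajectories to a fixed compact subset of $\Omega^\circ$.

In (U), $\rho_t(z)\ge ce^{-C|z|^2}$. So (11) gives $\mathbb E[e^{c|X_1-X_0|^2}\mid X_t=z]\le Ce^{C|z|^2}$. Jensen's inequality yields $|v_t(z)|\le C(1+|z|)$, which suffices.

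In (B), let $\varphi$ be affine, with $|\nabla\varphi|=1$ and $\varphi\ge0$ on $\Omega$. Given $X_t=z\in\Omega^\circ$, the law of $X_1$ is supported on a convex body containing $z$. Its density varies there by a factor of at most $L^4$. The average of a nonnegative affine function over a convex body is at least $1/(d+1)$ times its maximum. Hence $\mathbb E[\varphi(X_1)\mid X_t=z]\ge c_0\varphi(z)$ with $c_0=L^{-4}/(d+1)$, and
$$\frac{d}{dt}\varphi(z_t)=\frac{\mathbb E[\varphi(X_1)\mid X_t=z_t]-\varphi(z_t)}{1-t}\ge-\frac{1-c_0}{1-t}\,\varphi(z_t).$$
Thus $\varphi(z_t)\ge(1-t)^{1-c_0}\operatorname{dist}(\Omega_0,\partial\Omega)$.

Choose a fixed $t_1<1$ at which this bound is at least $2(1-t_1)\operatorname{diam}\Omega$. Since $|v|\le\operatorname{diam}\Omega$, at most half of this amount is lost after $t_1$. Therefore $\operatorname{dist}(z_t,\partial\Omega)\ge c$ for all $t$. ∎

## 5. The estimator and the upper bound

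### Construction

Fix $K\in C_c^\infty(B(0,1))$ with integral $1$ and vanishing moments of orders $1,\dots,\lfloor\beta\rfloor$. For $0<b\le1$, define a kernel $K_b(x,y)$ as follows.

- If $B(x,b)\subset\Omega$, let $K_b(x,y)=b^{-d}K((x-y)/b)$.
- If $x\notin\Omega$, let $K_b(x,y)=0$.
- Otherwise we are near the boundary in model (B). Fix a ball $B_*\subset\Omega$ and put $b'=b/(1+\operatorname{diam}\Omega)$. The ball $(1-b')x+b'B_*$ lies in $\Omega\cap B(x,b)$. Let $K_b(x,\cdot)$ be the kernel that evaluates at $x$ the $L^2$-projection, on this ball, onto polynomials of degree at most $\lfloor\beta\rfloor$.

Write $K_b\nu(x)=\int K_b(x,y)\,\nu(dy)$. These kernels reproduce polynomials, so scaling and Taylor's theorem give
$$|K_b(x,y)|\le Cb^{-d}1_{|x-y|\le b},\qquad \int|K_b(x,y)|\,p_i(y)\,dy\le CF(x),\qquad |K_bp_i-p_i|\le Cb^\beta F.\tag{12}$$

The form $\mathcal B=\mathcal B_{t,z}$ makes sense when one argument is a point mass. For example,
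$$\mathcal B_{t,z}(\delta_y,g)=t^{-d}(1,w)\,g(y+w),\qquad w=(z-y)/t.$$
Let $\hat\mu_0,\hat\mu_1$ be the empirical measures, and put $b=h^{3/2}/\bar t$. Define
$$\hat m_t(z)=\begin{cases}\mathcal B(K_h\hat\mu_0,K_h\hat\mu_1),&\bar t<h,\\[2pt] \mathcal B(\hat\mu_0,K_b\hat\mu_1)+\mathcal B(K_b\hat\mu_0,\hat\mu_1)-\mathcal B(K_b\hat\mu_0,K_b\hat\mu_1),&\bar t\ge h.\end{cases}$$
Write $\hat m=(\hat\rho,\hat j)$. Let $\hat v$ be the projection of $\hat j/\hat\rho$ onto the ball of radius $\log n$, with $\hat v=0$ if $\hat\rho\le0$.

Finally, run the Euler scheme
$$\hat z_t=x+\int_0^t\hat v_s(\check z_s)\,ds,\qquad\hat R(x)=\hat z_1.$$
Here, for $s\in[k/n,(k+1)/n)$, the point $\check z_s$ is $\hat z_{k/n}$ rounded to the lattice $n^{-1}\mathbb Z^d$.

### A linear expansion

Fix $x\in\Omega_0$ with trajectory $z_t$. Let $h$ be either of the bandwidths in Theorems 3 and 4. Define
$$G^0_t(y)=\begin{cases}\mathcal B_{t,z_t}(K_h\delta_y,p_1),&t<h,\\ \mathcal B_{t,z_t}(\delta_y,p_1),&h\le t\le1-h,\\0,&t>1-h,\end{cases}\qquad G^1_t(y)=\begin{cases}0,&t<h,\\ \mathcal B_{t,z_t}(p_0,\delta_y),&h\le t\le1-h,\\ \mathcal B_{t,z_t}(p_0,K_h\delta_y),&t>1-h.\end{cases}$$
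Let $T_t(z)=\rho_t(z)^{-1}(-v_t(z),I_d)$ be the derivative of $(\rho,j)\mapsto j/\rho$ at $m_t(z)$. Put
$$\xi_t=T_t(z_t)\sum_{i=0,1}\int G^i_t\,d(\hat\mu_i-p_i).$$

**Proposition 8.** *There is an event $\mathcal G$ of probability $1-O(n^{-2})$ on which, for all $t$, we have $\hat z_t\in\Omega_1$ and*
$$\hat z_t-z_t=\int_0^t\big(v_s(\hat z_s)-v_s(z_s)\big)ds+\int_0^t\xi_s\,ds+\varepsilon_t,\tag{13}$$
*where $\mathbb E\big[1_{\mathcal G}\sup_t|\varepsilon_t|^2\big]\le Ch^{2\beta+2}$.*

*Proof.* Write $A\prec B$ if $\|A\|_{L^q}\le C_{q,\epsilon}n^\epsilon B$ for all $q<\infty$ and $\epsilon>0$, uniformly in the other parameters. This relation is preserved by products, by integration in $t$, and by maxima over polynomially many indices.

Below, $\max_z$ runs over lattice points of $\Omega_1$, and $\kappa$ is a small positive constant. Put $\ell_t=\max(h,\bar t)$ and $\sigma_t=(n\ell_t^d)^{-1/2}$. Since $d\ge2$,
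$$\sigma_t\prec h^\beta,\qquad\int_0^1\sigma_t\,dt\prec h^{\beta+1}.$$

**(i) The error in $\hat m$.** The estimator is a two-sample U-statistic $n^{-2}\sum_{i,j}k(X_{0i},X_{1j})$. Its Hoeffding decomposition is
$$\hat m_t(z)-m_t(z)=\operatorname{bias}_{t,z}+\sum_{i=0,1}\int g^i_{t,z}\,d(\hat\mu_i-p_i)+\mathcal U_{t,z}.$$
Here $g^i_{t,z}(y)=\mathbb E[k\mid X_i=y]$, and $\mathcal U$ is completely degenerate.

If $\bar t<h$, the bias is $O(h^\beta)$ by (11) and (12). Otherwise it equals $-\mathcal B(K_bp_0-p_0,K_bp_1-p_1)=O(b^{2\beta})$. Since $\beta>1/2$,
$$|\operatorname{bias}_{t,z}|\le Ch^\beta(h/\ell_t)^{2\beta},\qquad\int_0^1\sup_z|\operatorname{bias}_{t,z}|\,dt\le Ch^{\beta+1}.\tag{14}$$

By (12), $k(y_0,y_1)$ is a sum of at most three terms. Each is bounded by $C(1+|y_0|+|y_1|)\,I_\lambda$, where
$$I_\lambda=\lambda^{-d}\,1\{|(1-t)y_0+ty_1-z|\le\lambda\}.$$
Here $\lambda=h$ if $\bar t<h$, and $\lambda\in\{tb,(1-t)b,b\}$ otherwise. In all cases $\lambda\ge h^{3/2}$. Boundedness of the densities gives
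$$\mathbb EI_\lambda\le C,\qquad\mathbb E[I_\lambda\mid X_i]\le C\max(\lambda,\bar t)^{-d}\le C\ell_t^{-d}.$$
Factors $1+|y_i|$ do not affect $\prec$ bounds, because $\mathbb P(|X_i|>\log n)$ decays faster than any power of $n$. We omit these factors in the rest of this proof.

By Bernstein's inequality,
$$|g|\le C\ell_t^{-d}\ \text{ and }\ \|g\|_{L^1(p_i)}\le\delta\quad\Longrightarrow\quad\int g\,d(\hat\mu_i-p_i)\prec\sqrt\delta\,\sigma_t+\sigma_t^2.\tag{15}$$
So both linear terms are $\prec\sigma_t$.

For the degenerate term and $q\ge2$, we use the Rosenthal-type inequality
$$\mathbb E|n^2\mathcal U|^q\le C_q\Big[(n^2\mathbb E|k|^2)^{q/2}+\sum_{i=0,1}n\,\mathbb E\big(n\mathbb E[|k|^2\mid X_i]\big)^{q/2}+n^2\mathbb E|k|^q\Big].$$
It follows from symmetrization, Khinchin's inequality and Rosenthal's inequality in each sample; see [11, Section 2]. For $|k|\le I_\lambda$, the bracket is at most
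$$C(n^2\lambda^{-d})^{q/2}\big[1+(n\ell_t^d)^{1-q/2}+(n^2\lambda^d)^{1-q/2}\big]\le C(n^2\lambda^{-d})^{q/2}.$$
Since $\beta+d/4>1$, it follows that
$$\mathcal U_{t,z}\prec n^{-1}h^{-3d/4}\prec h^{2\beta+d/4}\le h^{\beta+1+\kappa}.\tag{16}$$
Together, these bounds show that $e_t:=\max_z|\hat m_t(z)-m_t(z)|$ satisfies
$$e_t\prec h^\beta,\qquad\int_0^1e_t\,dt\prec h^{\beta+1},\qquad\int_0^1e_t^2\,dt\prec h^{2\beta+1}.\tag{17}$$

**(ii) Localization.** On $\Omega_1$,
$$\hat v-v=T(\hat m-m)+O\big(\log n\,|\hat m-m|^2\big).\tag{18}$$
This is Taylor's theorem when $|\hat m-m|$ is below a small constant. Otherwise it follows from $|\hat v|\le\log n$.

Hence $\int_0^1\max_z|\hat v_t-v_t|\,dt\prec h^{\beta+1}$. Also $|\hat z_t-\check z_t|\le C\log n/n$. Apply Gronwall's inequality up to the first exit from $\Omega_1$, and then Markov's inequality. With probability $1-O(n^{-2})$ there is no exit, and
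$$\sup_t\big(|\hat z_t-z_t|+|\check z_t-z_t|\big)\le h^{1+\beta/2}.$$
Call this event $\mathcal G$.

**(iii) Freezing the linear terms.** We claim that
$$\|g^0_{t,z}-G^0_t\|_{L^1(p_0)}\le Ch^{\beta/4}\qquad\text{if }|z-z_t|\le h^{1+\beta/2}\text{ and }t\le1-h.\tag{19}$$
For $\bar t\ge h$,
$$g^0_{t,z}(y)=\mathcal B_{t,z}(\delta_y,p_1)+\mathcal B_{t,z}(\delta_y-K_b\delta_y,\,K_bp_1-p_1).$$
By (11) and (12), the last term has $L^1(p_0)$-norm $O(b^\beta)=O(h^{\beta/2})$.

Put $u=(z_t-z)/t$. The distance from the first term to $G_t^0$ is
$$\int\big|(1,w)\,p_1(z+(1-t)w)-(1,w+u)\,p_1(z+(1-t)w+u)\big|\,p_0(z-tw)\,dw.$$
Where both arguments of $p_1$ lie in $\Omega$, Hölder continuity and (11) bound this by $C|u|^{1/2}$. In (B) there is also the region where exactly one argument lies in $\Omega$. There, $w$ lies in a fixed ball and in the symmetric difference of a convex set and its translate by $u/(1-t)$. This region has volume $O(|u|/(1-t))$. Since $|u|/(1-t)\le2h^{\beta/2}$, we obtain (19).

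For $t<h$, up to $O(h^\beta)$ in $L^1(p_0)$,
$$g^0_{t,z}(y)=\int(1,w)\,h^{-d}K\Big(\frac{z-tw-y}{h}\Big)\,p_1(z+(1-t)w)\,dw.$$
Replacing $z$ by $z_t$ changes this by $O(|z-z_t|/h+|z-z_t|^{1/2})$ in $L^1$. So (19) holds here too.

Now apply (15) to $g^0_{t,z}-G^0_t$. For $t>1-h$, use instead $\mathbb E[I_\lambda\mid X_0]\le C$, which makes the linear term $\prec n^{-1/2}$. The second sample is symmetric. We get
$$\int_0^1\max_{|z-z_t|\le h^{1+\beta/2}}\Big|\int(g^i_{t,z}-G^i_t)\,d(\hat\mu_i-p_i)\Big|\,dt\prec h^{\beta+1+\kappa}\qquad(i=0,1).\tag{20}$$

**(iv) Conclusion.** On $\mathcal G$, substitute (18) at $z=\check z_t$ into the definition of $\hat z$. The remainder in (13) consists of the following terms.

- The bias contributes at most $Ch^{\beta+1}$, by (14).
- The degenerate, quadratic and freezing errors are $\prec h^{\beta+1+\kappa}$, by (16), (17) and (20).
- Replacing $T_t(\check z_t)$ by $T_t(z_t)$ costs at most $Ch^{1+\beta/2}\int\Lambda(t)e_t\,dt\prec h^{1+3\beta/2}$.
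- Replacing $v_t(\check z_t)$ by $v_t(\hat z_t)$ costs $O(\log n/n)$.

Each has $L^2$-norm $O(h^{\beta+1})$. ∎

### Proof of the upper bound in Theorem 3

Let $t'=\max(t,h)$. Since $|z_t-x|\le Ct$, only values $|w|\ge|y-x|/t'-C$ enter $G_t^0(y)$. By (11),
$$p_0(y)^{1/3}|G^0_t(y)|\le Ct'^{-d}e^{-c|y-x|^2/t'^2}.\tag{21}$$
Integrating in $t$ gives
$$p_0(y)^{1/3}\int_0^1|G^0_t(y)|\,dt\le C(h+|y-x|)^{1-d}e^{-c|y-x|^2}.\tag{22}$$
The bound (22) also holds for $p_1$ and $G^1$, with $R(x)$ in place of $x$.

Consequently $W_t=\int_0^t\xi_s\,ds$ satisfies
$$\sup_t\mathbb E|W_t|^2\le\frac Cn\int(h+|u|)^{2-2d}e^{-c|u|^2}du\le Cs_n^2,\qquad s_n^2:=\begin{cases}h^{2-d}/n,&d\ge3,\\ \log(1/h)/n,&d=2.\end{cases}$$
On $\mathcal G$, Gronwall's inequality applied to (13) gives
$$|\hat R(x)-R(x)|\le|W_1|+C\int_0^1\Lambda(t)|W_t|\,dt+C\sup_t|\varepsilon_t|.$$
Off $\mathcal G$, the error is $O(\log n)$. The root mean squared error is therefore at most $C(s_n+h^{\beta+1})$. For $h=n^{-1/(2\beta+d)}$, this is $O(r_n)$. ∎

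## 6. Proof of Theorem 4

By Lemma 7 and Rademacher's theorem, each $v_t$ is differentiable almost everywhere. The flow carries $p_0$ to the density $\rho_t$. By Fubini's theorem, for almost every $x$ the derivative $D_t=\nabla v_t(z_t)$ exists for almost every $t$. Fix such an $x$. Then $|D_t|\le\Lambda(t)$, and dominated convergence gives
$$\int_0^1\sup_{|u|\le\delta}|v_t(z_t+u)-v_t(z_t)-D_tu|\,dt=o(\delta).\tag{23}$$
Let $\Phi_t$ solve $\dot\Phi_t=-\Phi_tD_t$ with $\Phi_1=I_d$. By (23) and Gronwall's inequality, $R$ is differentiable at $x$ and $\nabla R(x)=\Phi_0$.

For the present bandwidth, $h^{\beta+1}=o(s_n)$. Since $d\ge3$, (21) gives
$$\mathbb E\int_0^1|\xi_t|\,dt\le C\int_0^1\sigma_t\,dt\le Cs_n.$$
So $\sup_t|\hat z_t-z_t|=O_P(s_n)$. Then (13), (23) and variation of constants yield
$$\hat R(x)-R(x)=\sum_{i=0,1}\int\phi^i_n\,d(\hat\mu_i-p_i)+o_P(s_n),\qquad\phi_n^i=\int_0^1\Phi_tT_t(z_t)G^i_t\,dt.$$

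Substitute $t=hs$ and $y=x-hu$. As $h\to0$, we have $(z_t-x)/t\to v_0(x)=\mathbb EX_1-x$ and $\rho_t(z_t)\to p_0(x)$. For each $u$ and almost every $s$, the definition of $G^0_t$ gives
$$h^d\,T_t(z_t)G^0_t(y)\longrightarrow\frac1{p_0(x)}\begin{cases}K*\Gamma^1_s(u),&s<1,\\ \Gamma^1_s(u),&s>1.\end{cases}$$
By (21) we may integrate in $s$, so
$$h^{d-1}\phi_n^0(x-hu)\to\frac{\nabla R(x)\Psi_1(u)}{p_0(x)}.$$
By (22), the left side times $p_0(x-hu)^{1/2}$ is dominated by $C(1+|u|)^{1-d}$. This is square integrable because $d\geq3$. Also $\mathbb E|\phi^0_n(X_0)|\le C$. Hence
$$h^{d-2}\operatorname{Cov}\phi_n^0(X_0)\to\frac{\nabla R(x)\Sigma_1\nabla R(x)^\top}{p_0(x)}.$$
The symmetric calculation near $t=1$ gives $h^{d-2}\operatorname{Cov}\phi_n^1(X_1)\to\Sigma_0/p_1(R(x))$.

By (22), $\mathbb E|\phi_n^i(X_i)|^3\le Ch^{3-2d}$. The Lyapunov ratio is thus $O((nh^d)^{-1/2})\to0$. The two samples are independent, so the central limit theorem follows.

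Finally, as $r\to\infty$, uniformly over unit vectors $\theta$,
$$r^{d-1}\Psi_0(r\theta)\to\theta\int_0^\infty u^{d-1}p_0(\mathbb EX_0+u\theta)\,du.$$
The limit is a positive multiple of $\theta$. Hence $\Sigma_0$ is positive definite. ∎

## 7. The lower bound in Theorem 3

Let $p$ be the uniform density on $\Omega$ in model (B), and the standard Gaussian density in model (U). Let $\psi(u)=u_1\psi_0(|u|)$, where $\psi_0\in C_c^\infty(1/2,1)$ is nonnegative and nonzero. Put $h=n^{-1/(2\beta+d)}$. We compare the pairs $(p,p)$ and $(p+\Delta,p)$, where
$$\Delta(y)=\epsilon\sum_{\lambda\in\mathcal L}\lambda^{-1}\psi\Big(\frac{x-y}{\lambda}\Big).$$
The parameters are as follows, with $c_1$ a small constant.

- For $d\ge3$, take $\mathcal L=\{h\}$ and $\epsilon=c_1h^{\beta+1}$.
- For $d=2$, let $\mathcal L$ consist of the powers of $2$ in $[h,\sqrt h]$, and take $\epsilon=c_1(n\log n)^{-1/2}$.

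In both cases $\epsilon\le c_1h^{\beta+1}$ and $\epsilon|\mathcal L|\asymp r_n$. The summands have mean zero and disjoint supports. So $\|\Delta\|_{C^\beta}\le Cc_1$, and $p+\Delta\in\mathcal P$ for large $n$. Moreover,
$$\chi^2(p+\Delta,p)\le C\epsilon^2\sum_{\lambda\in\mathcal L}\lambda^{d-2}\le C/n.$$
The Kullback–Leibler divergence between the two experiments is therefore bounded. By Le Cam's two-point lemma, it suffices to show that the two values of $R(x)$ differ by at least $c\epsilon|\mathcal L|$.

Use primes for the perturbed pair. We have the exact identity
$$v'_t(z)-v_t(z)=\frac1{\rho'_t(z)}\int\big(w-v_t(z)\big)\,\Delta(z-tw)\,p(z+(1-t)w)\,dw.$$
On $\Omega_1$, the contribution of scale $\lambda$ is bounded by
$$C\epsilon\lambda^{-1}\min\big(1,(\lambda/t)^d\big).\tag{24}$$
Thus $\sup|v'-v|\to0$ on $\Omega_1$. Gronwall's inequality also gives $\sup_t|z_t'-z_t|\le C\epsilon|\mathcal L|$.

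Let $\tau=h^{1/4}$. Uniformly for $t\le\tau$, we have $(z_t'-x)/t\to v_0(x)$ and $\rho'_t(z'_t)\to p(x)$. In the scale-$\lambda$ part of $\int_0^\tau(v_t'-v_t)(z_t')\,dt$, substitute $t=\lambda s$. By (24) and dominated convergence, this part equals $\epsilon(\mathbf v+o(1))$, uniformly over $\lambda\in\mathcal L$, where
$$\mathbf v=\frac1{p(x)}\int_0^\infty\!\!\int w\,\psi(sw)\,p(\mathbb EX_1+w)\,dw\,ds.$$
The first coordinate of $\mathbf v$ is strictly positive. Since $\int_0^\tau\Lambda\to0$, it follows that
$$z'_\tau-z_\tau=\epsilon|\mathcal L|\,(\mathbf v+o(1)).$$

By (24),
$$\int_\tau^1\sup_{\Omega_1}|v'_t-v_t|\,dt\le C\epsilon\sum_{\lambda\in\mathcal L}(\lambda/\tau)^{d-1}=o(\epsilon).$$
Gronwall's inequality, run backward from time $1$, gives $|z'_\tau-z_\tau|\le C|z_1'-z_1|+o(\epsilon)$. Therefore $|R'(x)-R(x)|\ge c\epsilon|\mathcal L|\ge cr_n$. This completes the proof of Theorem 3. ∎
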